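\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{cl}[Thm]{Claim}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{situation}[Thm]{Situation}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{\textbf{Remark}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
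\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\rank}{\operatorname{rank}}

\title{Deformations of curves on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend Mori's lower bound for the dimension of the space of maps from a curve to complex log pairs with arbitrary singularities. If the curve is not contained in the singular locus or the boundary, then each of its points over the singular locus lowers the bound by at most $\dim X-2$, whatever the singularity and the order of contact. This constant is optimal. In positive characteristic no such bound exists, even for quotient singularities.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\CC$, except in Section~\ref{wild}.

The bend and break method starts from the following inequality.
\begin{Thm}[Mori \cite{mo79}, see \cite{ko96}, II.1]\label{mori}
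Let $X$ be a smooth quasi-projective variety of dimension $n$, and $f:C\to X$ a morphism from a smooth projective curve of genus $g$. Then
\[ \dim_{[f]}\Mor(C,X)\geq -K_X\cdot C+n(1-g).\]
\end{Thm}

Koll\'ar \cite{ko92} proved the same inequality when $X$ is a local complete intersection (LCI) and $f(C)$ meets the smooth locus. He also treated quotients of LCI singularities (LCIQ) by means of bug-eyed covers. Chen and Tseng \cite{ct09} replaced these covers by Deligne-Mumford stacks, and obtained an estimate in which every stacky point of the curve costs at most $n$. All these proofs rest on a locally free resolution of $f^*\Omega$ with two terms. They cover terminal singularities in dimension $3$, but not in higher dimensions: the cone over the quintic del Pezzo threefold is terminal and factorial, and is not LCIQ.

For a general $X$ one can lift $f$ to a resolution, or embed $X$ in a complete intersection. Either way the error depends on $X$ and grows with the order of contact of $f$ with the singular locus, so it may exceed the main term. The recent advances on rational curves take other routes. These include the optimal length of extremal rays \cite{jlr25}, \cite{fjlr26}, logarithmic bend and break \cite{ct26}, which uses the jets of \cite{gx26}, and free curves on klt Fano varieties \cite{xu26}. They construct new curves. To our knowledge, no uniform estimate for the deformations of a given curve was known beyond the LCIQ case.

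We prove such an estimate with no hypothesis on the singularities. For a closed point $x$ of a pair $(X,\Delta)$ of dimension $n\geq 2$, put
\begin{equation}\label{cx}
c(x)=\min\bigl\{\,n-2,\ \max\{0,\ n-1-\mld_x(X,\Delta)\}\bigr\}.
\end{equation}

\begin{Thm}[=Theorem~\ref{main}]\label{1main}
Let $(X,\Delta)$ be a pair of dimension $n\geq 2$, and $f:C\to X$ a morphism from a smooth projective curve of genus $g$ with $f(C)\not\subset X_{sing}\cup\Supp\Delta$. Put $\Sigma=f^{-1}(X_{sing})$. Then
\[ \dim_{[f]}\Mor(C,X)\geq -(K_X+\Delta)\cdot C+n(1-g)-\sum_{p\in\Sigma}c(f(p)).\]
In particular, the correction term is at most $(n-2)\Card(\Sigma)$.
\end{Thm}

The pair need not be log canonical, and the points of $\Sigma$ are counted without multiplicity. The constant $n-2$ cannot be lowered (Proposition~\ref{sharp}). In every positive characteristic, a single point over a wild quotient singularity can cost arbitrarily much (Proposition~\ref{charp}).

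When $X$ is LCIQ, a suitably ramified cover of $C$ lifts to the associated stack and needs no correction at all. This also remains true in general.

\begin{Thm}[=Theorem~\ref{cover}]\label{1cover}
There is an integer $m>0$, depending only on $X$, with the following property. Suppose that the map $f$ of Theorem~\ref{1main} factors through a finite morphism $C\to C_0$ of smooth curves whose ramification index at every point of $\Sigma$ is divisible by $m$. Then
\[ \dim_{[f]}\Mor(C,X)\geq -(K_X+\Delta)\cdot C+n(1-g).\]
\end{Thm}

Theorem~\ref{1main} is deduced from a local statement.

\begin{Thm}[=Theorem~\ref{local}]\label{1local}
Let $X$ be a terminal variety of dimension $n\geq 2$, and $Y\to X$ a resolution as in Situation~\ref{sit}. Let $\gamma:(\CC,0)\to (X,x)$ be a holomorphic germ not contained in $X_{sing}$. Then, on a small disc, $\gamma$ is a uniform limit of holomorphic maps whose lifts to $Y$ have intersection number at most $\max\{0,n-1-\mld_x X\}$ with $K_{Y/X}$.
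\end{Thm}

As applications we obtain bend and break for curves through singular points (Corollary~\ref{bandb}), and a bound for the smallest section of a fibration which does not depend on the singularities of the total space (Corollary~\ref{sections}).

The proof is modelled on an isolated quotient singularity $\CC^n/G$, where an arc $\gamma$ has a monodromy in $G$. Two things happen there. First, $\gamma(t^m)$ has trivial monodromy for a suitable $m$. Second, two arcs with inverse nontrivial monodromies are the branches of a balanced twisted node \cite{av02}, and their ages add up to $n$. A general singularity has no such group, but both facts have substitutes.

In Section~\ref{lifting} we measure the cost of an arc by projecting $X$ to $\PP^n$ and counting the conditions for a deformation to lift. This takes the place of obstruction theory (see \cite{ko10} for an elementary treatment of the smooth case). In Section~\ref{divisible} we show that $\gamma(t^m)$ costs nothing. That section depends on the recent preprint of Z. Xu \cite{xu26}. We use his theorem on free curves, and we adapt to arcs his method of choosing root orders backwards along a minimal model program (MMP). The main new step is in Section~\ref{annuli}. We place $\gamma(t^m)$ on an annulus which degenerates to a node with branches $\gamma(t)$ and $\gamma(t^{m-1})$, and compare dimensions. The global results are proved in Section~\ref{global}, and Section~\ref{examples} contains the examples.

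\subsection{Setting}
Varieties are irreducible and quasi-projective. We follow \cite{km98} for the terminology of the MMP.
\begin{Def}\hfill
\begin{enumerate}
\item A pair $(X,\Delta)$ consists of a normal variety $X$ and an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\QQ$-Cartier.
\item For a closed point $x\in X$, the number $\mld_x(X,\Delta)\geq-\infty$ is the infimum of the log discrepancies of the divisors over $X$ with center $x$. We omit $\Delta$ when it is zero. At a smooth point, $\mld_xX=\dim X$.
\item $\mK_g(X)$ is the stack of unmarked stable maps of genus $g$ to $X$.
\end{enumerate}
\end{Def}
For $f:C\to X$ we write $L\cdot C=\deg f^*L$. Analytic germs are reduced. The dimension of a space at a point is the largest dimension of a component through that point.

\section{Lifting discs}\label{lifting}
The following notation is in force until the end of Section~\ref{annuli}.

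\begin{situation}\label{sit}
$X$ is a terminal variety of dimension $n\geq 2$. The map $\mu:Y\to X$ is a projective resolution which is an isomorphism over the smooth locus, and $\mu^{-1}(X_{sing})=B=B_1+\dots+B_b$ is a simple normal crossing (snc) divisor. Thus $K_{Y/X}=\sum a_iB_i$ with all $a_i>0$. The morphism $\pi:X\to\PP^n$ is quasi-finite, with ramification divisor $R=K_X-\pi^*K_{\PP^n}$.
\end{situation}

A general linear projection gives such a $\pi$, \'etale at any prescribed smooth point. The divisor $R$ is effective and $\QQ$-Cartier, and we also write $R$ for its support. By purity of the branch locus, $\pi$ is \'etale outside $R$. In particular $X_{sing}\subset R$. The Jacobian determinant of $\pi\mu$ has divisor $\mu^*R+K_{Y/X}$.

\subsection{The defect of an arc}
We write $D=\{|t|\leq\rho\}$ for a closed disc and $D^\circ$ for its interior.

\begin{Def}\hfill
\begin{enumerate}
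\item An arc is a holomorphic germ $\gamma:(\CC,0)\to X$ whose image is not contained in $R$. A disc is a holomorphic map $\gamma$ from a neighborhood of $D$ to $X$ with $\gamma(\partial D)\cap R=\varnothing$. In both cases $\tilde\gamma$ denotes the unique lift to $Y$, and
\[ r(\gamma)=\deg\gamma^*R,\qquad k(\gamma)=\deg\tilde\gamma^*K_{Y/X},\]
the degrees being taken at $0$ or on $D$ respectively.
\item $D$ is small for an arc $\gamma$ if $\gamma$ is defined near $D$, maps $D\setminus\{0\}$ into $X\setminus R$, and maps $D$ into an affine open set $X^\circ$ such that a multiple of $R$ is principal on $X^\circ$ and $\pi(X^\circ)$ lies in a chart $\CC^n\subset\PP^n$. We then fix a closed embedding $X^\circ\subset\CC^q$.
\end{enumerate}
\end{Def}

Let $\gamma$ be an arc and $(T,0)$ an analytic germ. A \emph{deformation of $\pi\gamma$ over $T$} is a holomorphic germ $h:(T\times\CC,(0,0))\to\PP^n$ with $h(0,t)=\pi\gamma(t)$. Choose $D$ small for $\gamma$, with $h$ defined near $\{0\}\times D$. Since $\pi$ is \'etale along $\gamma(\partial D)$, the map $h$ has a unique lift near $\{0\}\times\partial D$ which extends $\gamma$. Expand this lift as
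\[ \sum_{j\in\ZZ}\alpha_j(\tau)t^j,\qquad \alpha_j:T\to\CC^q \text{ holomorphic}.\]
The \emph{lifting locus} of $h$ is the analytic germ
\[ L(h)=\{\tau\in T:\ \alpha_j(\tau)=0\text{ for all }j<0\}.\]
Over $L(h)$ the lift extends across $D$, holomorphically in $(\tau,t)$. By the identity theorem the extension has values in $X^\circ$ and lifts $h$. By the maximum principle it tends uniformly to $\gamma$ as $\tau\to 0$. The germ $L(h)$ does not depend on $D$ or on the coordinate $t$, because $\pi$ is \'etale along $\gamma(D\setminus\{0\})$.

\begin{Def}
The defect of an arc $\gamma$ is
\[ \delta(\gamma)=\sup_{T,h}\bigl(\dim T-\dim L(h)\bigr)-r(\gamma).\]
It is zero if $\gamma(0)\notin R$. If $\phi$ is a map from a Riemann surface with $\phi^{-1}(R)$ finite, then $\delta(\phi)$ is the sum of the defects of its germs.
\end{Def}

\subsection{Three properties of the defect}

\begin{Lem}\label{several}
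Let $\mC\to(T,0)$ be a holomorphic family of smooth curves. Let $A\subset\mC_0$ be a closed disc, a closed annulus or a compact curve. Let $\phi$ be a holomorphic map from a neighborhood of $A$ in $\mC_0$ to $X$, such that $\phi^{-1}(R)$ is a finite subset of the interior of $A$. Let $h:\mC\to\PP^n$ extend $\pi\phi$. Then there is a subgerm $L\subset T$ with
\[ \dim L\geq\dim T-\deg\phi^*R-\delta(\phi)\]
such that, near $A$, the restriction of $h$ to $\mC|_L$ has a lift to $X$ extending $\phi$.
\end{Lem}
\begin{proof}
The family is a product near each point of $\phi^{-1}(R)$. Go through these points one at a time, each time replacing $T$ by the lifting locus. This gives $L$, together with lifts on small discs about the points. Along the rest of $A$ the map $\pi$ is \'etale, so there the lift exists and is unique. By uniqueness the lifts agree near the boundary circles.
\end{proof}

\begin{Lem}\label{trivial}
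For every arc or disc $\gamma$ we have $\delta(\gamma)\leq k(\gamma)$.
\end{Lem}
\begin{proof}
It suffices to treat an arc. Let $h$ be a deformation of $\pi\gamma$ over $T$, and shrink $D$ so that $\tilde\gamma(D)$ lies in a coordinate chart of $Y$. Let $\mA$ be the Banach algebra of continuous functions on $D$ which are holomorphic on $D^\circ$. Composition with $\pi\mu$ is a holomorphic map $\Pi$ from a neighborhood of $\tilde\gamma$ in $\mA^n$ to $\mA^n$. Its derivative at $\tilde\gamma$ is multiplication by the Jacobian matrix of $\pi\mu$ along $\tilde\gamma$. The determinant of this matrix vanishes only at $0$, to order $e=r(\gamma)+k(\gamma)$. So the derivative is injective, with closed image of codimension $e$.

By the inverse function theorem, $\Pi$ maps a neighborhood of $\tilde\gamma$ isomorphically onto a submanifold which is defined near $\pi\gamma$ by $e$ holomorphic equations. Pull these back by $\tau\mapsto h(\tau,\cdot)$. Their common zero set lies in $L(h)$, so $\dim L(h)\geq\dim T-e$.
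\end{proof}

\begin{Lem}\label{semicont}
Let $D$ be small for an arc $\gamma$. Suppose that discs $\gamma_\nu$ converge uniformly on $D$ to $\gamma$, and that $\delta(\gamma_\nu)\leq c$ for all $\nu$. Then $\delta(\gamma)\leq c$.
\end{Lem}
\begin{proof}
Let $h$ be a deformation of $\pi\gamma$ over $T$. The points of $\gamma_\nu^{-1}(R)$ tend to $0$, and $r(\gamma_\nu)=r(\gamma)$ for large $\nu$. We may therefore shrink $D$, so that $h$ is defined near $\{0\}\times D$ and the convergence is uniform near $D$. In the chart $\CC^n$ put
\[ h_\nu=h+\pi\gamma_\nu-\pi\gamma.\]
Fix a small representative of $T$, closed in an open subset of some $\CC^N$. For large $\nu$, the map $h_\nu$ has a lift near $T\times\partial D$ extending $\gamma_\nu$, and these lifts converge uniformly to the lift of $h$. Their negative Laurent coefficients define analytic sets $L_\nu\subset T$, and converge to the equations of $L=L(h)$. By Lemma~\ref{several},
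\[ \dim_0L_\nu\geq\dim_0T-r(\gamma)-c.\]

Choose a linear subspace $H\subset\CC^N$ of codimension $\dim_0L$ and a small closed ball $\mathbb B$ about $0$ with $L\cap H\cap\partial\mathbb B=\varnothing$. By compactness, $L_\nu\cap H\cap\partial\mathbb B=\varnothing$ for large $\nu$. Then $L_\nu\cap H\cap\mathbb B$ is a compact analytic subset of an open ball, so it is finite. Hence $\dim_0L\geq\dim_0L_\nu$.
\end{proof}

\section{Divisible arcs}\label{divisible}
We need the following result. The statement in \cite{xu26} is stronger, as it gives logarithmic freeness.

\begin{Thm}[Xu \cite{xu26}, Theorem 3.1 and Lemma 2.7]\label{xu}
Let $(G,\Gamma)$ be a projective dlt pair of positive dimension, where
\[ \Gamma=\sum_k\Bigl(1-\frac1{r_k}\Bigr)\Gamma_k+\sum_j\Gamma'_j\]
with distinct prime divisors $\Gamma_k,\Gamma'_j$ and integers $r_k\geq2$. Assume that $-(K_G+\Gamma)$ is nef and big and that $\lfloor\Gamma\rfloor$ is $\QQ$-Cartier. Choose any positive integers $m_j$. Let $\mG$ be the root stack of the snc locus of $(G,\Gamma)$, of order $r_k$ along $\Gamma_k$ and $m_j$ along $\Gamma'_j$. Then there is a morphism $\ell:\PP^1\to\mG$, nonconstant in $G$, such that $\ell^*T_{\mG}$ is globally generated. It can be chosen to avoid any given closed subset of codimension at least $2$.
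\end{Thm}

\begin{Prop}\label{div}
There is an integer $m>0$, depending only on $\mu$, such that $\delta(\gamma)\leq0$ for every arc $\gamma$ for which all the orders $\ord\tilde\gamma^*B_i$ are divisible by $m$. In particular, $\delta(\gamma(t^m))\leq0$ for every arc $\gamma$.
\end{Prop}

\begin{proof}
We first order the components of $B$. Write $K_Y+B=\mu^*K_X+\Lambda$, where $\Lambda=\sum(a_i+1)B_i$. For a small rational $\epsilon>0$ the pair $(Y,B-\epsilon\Lambda)$ is klt, and its log canonical divisor is numerically equivalent to $(1-\epsilon)(K_Y+B)$ over $X$. By \cite{bchm}, Corollary 1.4.2, it has a terminating MMP over $X$. This is also a $(K_Y+B)$-MMP, so every model in it is $\QQ$-factorial and is dlt with the transform of $B$ as boundary. On the last model the transform of $\Lambda$ is effective, exceptional and nef over $X$. It vanishes by the negativity lemma. So every $B_i$ is contracted, and we number them in the order in which this happens.

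Say that an arc $\gamma$ has \emph{type $(i,m)$} if $\ord\tilde\gamma^*B_j$ is zero for $j<i$ and is divisible by $m$ for $j\geq i$.

\begin{cl}\label{wedge}
Given $1\leq i\leq b$ and $m>0$, there are an integer $d>0$ and a dense open set $B_i^\circ\subset B_i\setminus\bigcup_{j\neq i}B_j$, both independent of $\pi$, with the following property. Every arc $\gamma$ with $\tilde\gamma(0)\in B_i^\circ$ and $\ord\tilde\gamma^*B_i=d$ is, on a small $D$, a uniform limit of discs all of whose germs have type $(i+1,m)$.
\end{cl}

Granting the claim, we show by descending induction on $i$ that there is an $m$ for which every arc of type $(i,m)$ has defect at most $0$. For $i=b+1$ this is Lemma~\ref{trivial}. Suppose that it holds for the type $(i+1,m)$, and take $d$ and $B_i^\circ$ as in the claim. By Lemma~\ref{semicont}, the arcs considered in the claim have defect at most $0$.

Let $\gamma$ have type $(i,md)$. We may assume that $e=\ord\tilde\gamma^*B_i>0$. Choose coordinates $z_1,\dots,z_n$ at $\tilde\gamma(0)$ in which the components of $B$ are coordinate hyperplanes and $B_i=\{z_1=0\}$. Write $\tilde\gamma=(t^eu(t),z_2(t),\dots,z_n(t))$ with $u$ a unit. Take $N$ larger than all the orders $\ord\tilde\gamma^*B_j$, and consider the disc
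\[ \Bigl(u(t)\prod_{l=1}^{e/d}(t-\epsilon_l)^d,\ z_2(t)+\lambda_2t^N,\ \dots,\ z_n(t)+\lambda_nt^N\Bigr).\]
Here the $\epsilon_l$ are small, distinct and nonzero, and the $\lambda_j$ are small and general. At $t=\epsilon_l$ this disc has contact of order $d$ with $B_i$, at a point of $B_i^\circ$. All its other germs have type $(i+1,m)$. So its defect is at most $0$, and Lemma~\ref{semicont} gives $\delta(\gamma)\leq0$. This completes the induction, and the case $i=1$ is the proposition.
\end{proof}

\begin{proof}[Proof of Claim~\ref{wedge}]
Let $\varphi:X'\to X''$ be the step of the MMP which contracts $B_i$. Let $F$ and $B'$ be the transforms on $X'$ of $B_i$ and of $\sum_{j>i}B_j$. The pair $(X',F+B')$ is dlt, and both $-(K_{X'}+F+B')$ and $-F$ are $\varphi$-ample.

\medskip
{\bf Step 1:} A smooth stack along $F$.

The divisor $F$ is normal, and $(K_{X'}+F+B')|_F=K_F+\Gamma$ with $(F,\Gamma)$ dlt. At a general point of a prime divisor $P\subset F$ there are two possibilities (see \cite{ketc}, Proposition 16.6, and \cite{ko13}, Chapter 4):
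\begin{enumerate}
\item $P\subset B'$. Then $(X',F+B')$ is snc, and $P$ has coefficient $1$ in $\Gamma$.
\item $P\not\subset B'$. Then $(X',F)$ is analytically the product of $\CC^{n-2}$ with the quotient of $(\CC^2,\text{an axis})$ by a cyclic group of order $r\geq1$, acting freely outside the origin. The coefficient of $P$ in $\Gamma$ is $1-1/r$.
\end{enumerate}
In particular $\lfloor\Gamma\rfloor=B'|_F$ is $\QQ$-Cartier.

Outside a closed set of codimension at least $2$, the variety $X'$ is isomorphic to an open subset of $Y\setminus\bigcup_{j<i}B_j$. The components of this closed set which are not contained in $F$ meet $F$ in codimension at least $2$ in $F$. Hence there is an open set $U\subset X'$ such that $F\setminus U$ has codimension at least $2$ in $F$, every point of $F\cap U$ has one of the two forms above, and $U\setminus F$ is an open subset of $Y\setminus\bigcup_{j\leq i}B_j$.

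Take the smooth Deligne-Mumford stack associated with the quotient singularities of $U$ (\cite{vi89}, Proposition 2.8), and then its $m$-th root along each component of $B'$. The result is a smooth separated Deligne-Mumford stack $\mU$. The inverse image $\mF$ of $F$ is a smooth divisor in $\mU$. The local forms show that $\mF$ is the root stack of $F\cap U$, of order $m$ along the divisors in (1) and of order $r$ along those in (2).

\medskip
{\bf Step 2:} Rational curves in $\mF$.

Let $G$ be a general fiber of the Stein factorization of $\varphi|_F$. The pair $(G,\Gamma|_G)$ satisfies the hypotheses of Theorem~\ref{xu}, and $G\setminus U$ has codimension at least $2$ in $G$. The inverse image of $G$ in $\mF$ has trivial normal bundle. So there is a map $\ell:\PP^1\to\mF$, nonconstant in $G$, with $\ell^*T_{\mF}$ globally generated. Put
\[ d=-\deg\ell^*\mO_{\mU}(\mF)>0.\]

As $H^1(\ell^*T_{\mF}(-1))=0$, evaluation at $0\in\PP^1$ is smooth on the space of deformations of $\ell$. Therefore every point of a dense open subset of $F$ is the image of $0$ under a deformation of $\ell$ along which $T_{\mF}$ is still globally generated. These deformations have the same degree $-d$ on $\mF$, and they are contracted in $X$. Shrink the open subset so that it misses $B'$, and so that $\mU$, $X'$ and $Y$ are isomorphic near it. This defines $B_i^\circ$.

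\medskip
{\bf Step 3:} Deforming the arc.

Let $\gamma$ be as in the claim, and choose $\ell$ as in Step 2 with $\ell(0)=\tilde\gamma(0)$. Let $S$ be the blow-up of $\Spec\CC\{s,t\}$ at its closed point. Let $E$ be the exceptional curve and $H$ the strict transform of $\{s=0\}$. Identify $E$ with $\PP^1$ so that $E\cap H=\{0\}$. We construct a morphism $\Phi:S\to\mU$ with
\begin{equation}\label{Phi}
\Phi|_E=\ell,\qquad\Phi|_H=\tilde\gamma,\qquad\Phi^*\mF=dE.
\end{equation}

The divisors $dE$ and $\mF$ define morphisms from $S$ and $\mU$ to $[\mathbb A^1/\mathbb G_m]$. Let $\mV$ be their fiber product. It is a separated Deligne-Mumford stack, smooth over $S$, whose relative tangent bundle is the pullback of $T_{\mU}(-\log\mF)$. Its sections over $S$ are the morphisms $\Phi$ with $\Phi^*\mF=dE$.

Compare the pullbacks of $\mO(dE)$ and $\mO(\mF)$, with their canonical sections. On $E$ both are isomorphic to $(\mO(-d),0)$, and on $H$ both are isomorphic to $(\mO,t^d)$. The isomorphism on $E$ can be rescaled to agree with the one on $H$ at $E\cap H$. So $\ell$ and $\tilde\gamma$ give a section of $\mV$ over $E+H$.

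For $j\geq1$, the ideal of $jE+H$ in $(j+1)E+H$ has square zero and is isomorphic to $\mO_{\PP^1}(j-1)$. The obstruction to extending a section across this thickening lies in
\[ H^1\bigl(\PP^1,\ell^*T_{\mU}(-\log\mF)\otimes\mO(j-1)\bigr).\]
This group vanishes, because $\ell^*T_{\mU}(-\log\mF)$ is an extension of $\ell^*T_{\mF}$ by $\mO$. We obtain a formal section along $E$. By Grothendieck's existence theorem and Tannaka duality (\cite{hr19}, Theorem 1.1), it comes from a section over the base change of $S$ to $\CC[[s,t]]$. The functor of sections of $\mV$ with the given restriction to $E+H$ is locally of finite presentation over $\CC\{s,t\}$. Artin's approximation theorem \cite{ar68} now gives $\Phi$ satisfying (\ref{Phi}).

The composite $S\to\mU\to X$ contracts $E$, so it descends to a holomorphic germ $(s,t)\mapsto\gamma_s(t)$ with $\gamma_0=\gamma$. For $s\neq0$, the disc $\gamma_s$ factors through $\mU\setminus\mF$. This is the $m$-th root stack of an open subset of $Y\setminus\bigcup_{j\leq i}B_j$ along the divisors $B_j$ with $j>i$. Thus all germs of $\gamma_s$ have type $(i+1,m)$.
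\end{proof}

\section{Degenerating annuli}\label{annuli}
So far we have bounded lifting loci from below. We also need a bound from above. The next lemma is an infinitesimal form of the change of variables formula \cite{dl99}, and of the description of minimal log discrepancies by arcs \cite{emy03}.

Let $D$ be small for an arc $\gamma$. Let $V$ be the space of polynomial maps $\CC\to\CC^n$ of degree at most $N$, and put $v=\dim V$. Let $L_\gamma\subset V$ be a small representative of the lifting locus of $(P,t)\mapsto\pi\gamma(t)+P(t)$. For $P\in L_\gamma$, write $\gamma_P$ for the lifted disc. Note that $r(\gamma_P)=r(\gamma)$.

\begin{Lem}\label{rank}
The following holds for $N$ large. Let $\Omega$ be a connected complex manifold and $P:\Omega\to L_\gamma$ a holomorphic map. Then at all points $\omega$ of a dense open subset of $\Omega$:
\begin{enumerate}
\item $\rank dP\leq v-r(\gamma)-k(\gamma_{P(\omega)})$;
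\item $\rank dP\leq v-r(\gamma)-k(\gamma_{P(\omega)})-1$, if $\gamma_P(0)\in X_{sing}$ on all of $\Omega$;
\item $\rank dP\leq v-r(\gamma)-\mld_zX$, if $\gamma_P(0)$ is a fixed point $z$ on all of $\Omega$.
\end{enumerate}
\end{Lem}
\begin{proof}
The discs form a holomorphic map $\Omega\times D^\circ\to X$, which lifts to a meromorphic map to $Y$. The indeterminacy locus of the lift has codimension at least $2$. It lies in the inverse image of $R$, which is finite over $\Omega$. So its image is a proper analytic subset of $\Omega$. Take $\omega$ outside this subset. Put $\eta=\tilde\gamma_{P(\omega)}$, $r=r(\gamma)$ and $k=k(\gamma_{P(\omega)})$.

The differential of $\pi\mu$ gives an injection
\[ J:H^0(D^\circ,\eta^*T_Y)\to\mO(D^\circ)^n\]
whose cokernel has length $r+k$. Let $I\subset T_{\eta(0)}Y$ be the image of the differential at $\omega$ of the map $ev:\omega'\mapsto\tilde\gamma_{P(\omega')}(0)$, and let $\beta$ be the codimension of $I$. Differentiating the identity $\pi\mu\tilde\gamma_P=\pi\gamma+P$ shows that the image of $dP$ lies in
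\[ \mE=J\bigl(\{\xi:\xi(0)\in I\}\bigr).\]
This is a submodule of $\mO(D^\circ)^n$ of colength $r+k+\beta$.

Since $K_{Y/X}\leq a\,\mu^*R$ for some constant $a$, the colength is at most $(a+1)r+n$. Take $N$ larger than this number. Then $V$ maps onto $\mO(D^\circ)^n/\mE$, by polynomial interpolation. Hence
\[ \rank dP\leq\dim(V\cap\mE)=v-r-k-\beta.\]
This proves (1). In case (2) the map $ev$ has values in $B$, so $\beta\geq1$.

In case (3) the map $ev$ has values in $\mu^{-1}(z)$. Among the components of $\mu^{-1}(z)$ through $\eta(0)$, let $Z$ have the largest dimension. Then $\beta\geq n-\dim Z$. Blowing up the generic point of $Z$ gives a divisor with center $z$. Its log discrepancy over $X$ is
\[ n-\dim Z+\sum_{B_i\supset Z}a_i\leq\beta+k.\]
So $\beta+k\geq\mld_zX$.
\end{proof}

\begin{Thm}\label{local}
Let $\gamma$ be an arc and $x=\gamma(0)$. On a small $D$, the arc $\gamma$ is a uniform limit of discs $\gamma_\nu$ with
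\[ k(\gamma_\nu)\leq\max\{0,\ n-1-\mld_xX\}.\]
Consequently $\delta(\gamma)\leq\max\{0,\ n-1-\mld_xX\}$.
\end{Thm}

Any germ not contained in $X_{sing}$ is an arc for a general choice of $\pi$, so this gives Theorem~\ref{1local}.

\begin{proof}
The second assertion follows from the first by Lemmas~\ref{trivial} and~\ref{semicont}. Take $m\geq2$ as in Proposition~\ref{div}. Put
\[ r=r(\gamma),\qquad\gamma'(y)=\gamma(y^{m-1}),\]
so that $r(\gamma')=(m-1)r$. Choose the radius $\rho<1$ of $D$ so that the disc of radius $3\rho$ is small for $\gamma$. Choose $N$ so that Lemma~\ref{rank} applies to both $\gamma$ and $\gamma'$.

\medskip
{\bf Step 1:} A family of annuli.

For small $s\in\CC$, let
\[ A_s=\{(t,y)\in D\times D:\ ty=s^m\}.\]
This is an annulus for $s\neq0$, and the union of two discs for $s=0$. Consider the polynomial
\[ \psi=t+\frac{(y+s)^m-s^m}{y}.\]
We have $|\psi|<3\rho$ on $A_s$, so we can define $\phi_s=\gamma\circ\psi:A_s\to X^\circ$.

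On $A_0$ we have $\psi=t+y^{m-1}$. Thus the two branches of $\phi_0$ are $\gamma$ and $\gamma'$. For $s\neq0$ we have $\psi=(y+s)^m/y$ on $A_s$. Thus $\phi_s$ can meet $R$ only at the interior point $y=-s$, and its germ there is $\gamma(u^m)$ in a suitable coordinate $u$. By Proposition~\ref{div},
\begin{equation}\label{generic}
\deg\phi_s^*R=mr,\qquad\delta(\phi_s)\leq0\qquad(s\neq0).
\end{equation}

\medskip
{\bf Step 2:} Passing to the limit.

Let $W=\{(P,Q)\in V\times V:P(0)=Q(0)\}$, a vector space of dimension $2v-n$. For $(s,P,Q)$ near the origin of $\CC\times W$, consider the map
\[ h=\pi\phi_s+P(t)+Q(y)-P(0):A_s\to\CC^n.\]
Near each of the two boundary circles $|t|=\rho$ and $|y|=\rho$, it has a unique lift close to $\phi_s$. Write these lifts as $\sum\alpha_jt^j$ and $\sum\alpha'_jy^j$. The coefficients are holomorphic in $(s,P,Q)$. Let $M\subset\CC\times W$ be the analytic set defined near the origin by
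\[ \alpha_0=\alpha'_0,\qquad\alpha_{-j}=s^{mj}\alpha'_j,\qquad\alpha'_{-j}=s^{mj}\alpha_j\qquad(j>0).\]
These equations say exactly that the two lifts extend to one holomorphic map on $A_s$, namely $\alpha_0+\sum_{j>0}(\alpha_jt^j+\alpha'_jy^j)$. In particular, the fiber of $M$ over $s=0$ is
\[ M_0=\{(P,Q)\in L_\gamma\times L_{\gamma'}:\ \gamma_P(0)=\gamma'_Q(0)\}.\]

For $s\neq0$, Lemma~\ref{several} and (\ref{generic}) show that the fiber $M_s$ has dimension at least $2v-n-mr$ at $(s,0,0)$. The local dimension of the fibers of a holomorphic map is upper semicontinuous. Hence the germ of $M_0$ at the origin has an irreducible component $M'$ with
\begin{equation}\label{Mprime}
\dim M'\geq2v-n-mr.
\end{equation}

\medskip
{\bf Step 3:} Separating the branches.

Take a small representative of $M'$ whose smooth locus $\Omega$ is connected. Let $p:M'\to L_\gamma$ be the first projection. Let $(P,Q)\in M'$ and $z=\gamma_P(0)$. The fiber of $p$ through $(P,Q)$ embeds in the analytic set $\{Q'\in L_{\gamma'}:\gamma'_{Q'}(0)=z\}$. Applying Lemma~\ref{rank}(3) to the components of the smooth locus of this set, we get
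\begin{equation}\label{fiber}
\dim_{(P,Q)}p^{-1}(P)\leq v-(m-1)r-\mld_zX.
\end{equation}
At the origin we have $z=x$. By upper semicontinuity, after shrinking $M'$, the inequality (\ref{fiber}) also holds everywhere with $\mld_xX$ in place of $\mld_zX$. Together with (\ref{Mprime}) this gives, at a general point of $\Omega$,
\begin{equation}\label{lower}
\rank dp\geq v-r-n+\max\{\mld_zX,\ \mld_xX\}.
\end{equation}

\medskip\noindent
Case I: $z$ is a smooth point of $X$ for general $(P,Q)\in\Omega$.

Then $\mld_zX=n$, so $\rank dp\geq v-r$. Lemma~\ref{rank}(1) gives $k(\gamma_P)=0$.

\medskip\noindent
Case II: $z\in X_{sing}$ for all $(P,Q)\in\Omega$.

Lemma~\ref{rank}(2) and (\ref{lower}) give $k(\gamma_P)\leq n-1-\mld_xX$ for general $(P,Q)$.

\medskip
In both cases, let the general point $(P,Q)$ tend to the origin. The discs $\gamma_P$ then tend uniformly to $\gamma$.
\end{proof}

\section{Deformations and Bend-and-Break}\label{global}

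\begin{Thm}\label{main}
Let $(X,\Delta)$ be a pair of dimension $n\geq2$, and $f:C\to X$ a morphism from a smooth projective curve of genus $g$ with $f(C)\not\subset X_{sing}\cup\Supp\Delta$. Put $\Sigma=f^{-1}(X_{sing})$, and define $c$ by (\ref{cx}). Then
\[ \dim_{[f]}\Mor(C,X)\geq-(K_X+\Delta)\cdot C+n(1-g)-\sum_{p\in\Sigma}c(f(p)).\]
If $f$ is nonconstant, then also
\[ \dim_{[f]}\mK_g(X)\geq-(K_X+\Delta)\cdot C+(n-3)(1-g)-\sum_{p\in\Sigma}c(f(p)).\]
\end{Thm}

\begin{proof}
Constant maps form a family of dimension $n$, so we may assume that $f$ is nonconstant.

\medskip
{\bf Step 1:} $X$ is terminal and $\Delta=0$.

Choose $\mu$ and $\pi$ as in Situation~\ref{sit}, with $f(C)\not\subset R$. Let $T$ be the germ of $\Mor(C,\PP^n)$ at $[\pi f]$. By Theorem~\ref{mori},
\[ \dim T\geq-\pi^*K_{\PP^n}\cdot C+n(1-g).\]
By Lemma~\ref{several}, the universal map lifts to a deformation of $f$ over a subgerm $L\subset T$ with
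\begin{equation}\label{withdefect}
\dim L\geq\dim T-R\cdot C-\delta(f)\geq-K_X\cdot C+n(1-g)-\delta(f).
\end{equation}
The induced holomorphic map $L\to\Mor(C,X)$ is injective, since composing with $\pi$ recovers the inclusion of $L$. The defect of $f$ is at most $0$ at a point outside $\Sigma$, by Lemma~\ref{trivial}. At $p\in\Sigma$ it is at most $c(f(p))$, by Theorem~\ref{local} and the inequality $\mld_{f(p)}X>1$. This proves the first bound.

For the second bound, let $T$ be the germ of an \'etale chart of $\mK_g(\PP^n)$ at $[\pi f]$. Its dimension is at least $-\pi^*K_{\PP^n}\cdot C+(n-3)(1-g)$. The same argument gives a map $L\to\mK_g(X)$ with finite fibers.

\medskip
{\bf Step 2:} The general case.

Take a projective resolution of $X$ which is an isomorphism over the smooth locus, and run an MMP over $X$ for its canonical divisor \cite{bchm}. We obtain $\theta:X'\to X$, still an isomorphism over the smooth locus, where $X'$ is terminal and $K_{X'}$ is $\theta$-nef. Write
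\[ K_{X'}+\Delta'=\theta^*(K_X+\Delta).\]
By the negativity lemma, $\Delta'\geq0$. The lift $f':C\to X'$ of $f$ does not map into $X'_{sing}\cup\Supp\Delta'$. Hence
\[ -K_{X'}\cdot C\geq-(K_X+\Delta)\cdot C.\]
Moreover $f'^{-1}(X'_{sing})\subset\Sigma$, and $\mld_{f'(p)}X'\geq\mld_{f(p)}(X,\Delta)$ for every $p$. So the bounds of Step 1 for $f'$ are at least the bounds claimed for $f$. Finally, a small deformation of $f'$ meets the locus where $\theta$ is an isomorphism, so it is determined by its composite with $\theta$.
\end{proof}

\begin{Thm}\label{cover}
There is an integer $m>0$, depending only on $X$, with the following property. Suppose that the map $f$ of Theorem~\ref{main} factors through a finite morphism $C\to C_0$ of smooth curves whose ramification index at every point of $\Sigma$ is divisible by $m$. Then both bounds hold without the sum over $\Sigma$.
\end{Thm}
\begin{proof}
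Fix $X'$ as in Step 2 above, fix a resolution of $X'$, and take $m$ from Proposition~\ref{div}. The lift of $f$ to this resolution factors through $C_0$. So all its orders of contact with the exceptional divisors are divisible by $m$, and $\delta(f')\leq0$. Use this in (\ref{withdefect}) and in its analogue for $\mK_g$.
\end{proof}

\begin{Rem}
The hypothesis $f(C)\not\subset X_{sing}$ cannot be dropped in this generality. Let $L$ be a line bundle of negative degree on $C$, and let $X$ be the hypersurface in the total space of $L^{\oplus3}$ defined by a smooth plane quartic. The zero section is the only complete curve in $X$. Its anticanonical degree is $2-2g-\deg L$, which can be arbitrarily large. We do not treat curves contained in the singular locus of a klt variety.
\end{Rem}

\subsection{Applications}

\begin{Cor}\label{bandb}
In Theorem~\ref{main}, assume that $X$ is projective, and put $s=\Card(\Sigma)$.
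\begin{enumerate}
\item Suppose that $g\geq1$ and $-(K_X+\Delta)\cdot C>ng+(n-2)s$. Then for every $p\in C$, the cycle $f_*C$ is algebraically equivalent to an effective cycle containing a rational curve through $f(p)$.
\item Suppose that $g=0$ and $-(K_X+\Delta)\cdot C>n+1+(n-2)s$. Then $f_*C$ is algebraically equivalent to a connected effective cycle of rational curves which passes through $f(0)$ and $f(\infty)$ and is not integral.
\end{enumerate}
\end{Cor}
\begin{proof}
Since $\dim X=n$, fixing the image of one point lowers the dimension of $\Mor(C,X)$ by at most $n$. So $f$ moves in a family of dimension at least $1$ fixing $p$ in case (1), and of dimension at least $2$ fixing $0$ and $\infty$ in case (2). Apply Mori's lemmas (\cite{de}, Propositions 3.1 and 3.2).
\end{proof}

\begin{Cor}\label{sections}
Let $X$ be a normal projective variety of dimension $n\geq2$ with $K_X$ $\QQ$-Cartier. Let $X\to C$ be a surjection onto a smooth curve of genus $g$, such that $X_{sing}$ is contained in $s$ fibers. If there is a section, then there is a section $\sigma$ with
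\[ -K_{X/C}\cdot\sigma\leq(n-1)g+(n-2)s.\]
\end{Cor}
By \cite{ghs03}, a section exists whenever the general fiber is rationally connected.
\begin{proof}
Let $\sigma$ be a section of least degree with respect to an ample divisor. Near $[\sigma]$, the stack $\mK_g(X)$ is the space of sections. By Theorem~\ref{main}, its dimension is at least
\[ -K_{X/C}\cdot\sigma+(n-1)(1-g)-(n-2)s.\]
It remains to show that this dimension is at most $n-1$. If it were larger, there would be a nonconstant family of sections of the same degree, over a smooth curve $T$, with a fixed value at some $p\in C$. Let $\overline T$ be the smooth completion of $T$. By the rigidity lemma, the map $\overline T\times C\dashrightarrow X$ is not a morphism. So some limit cycle is the sum of a section and a nonzero effective cycle. This section has smaller degree than $\sigma$, a contradiction.
\end{proof}

\section{Examples}\label{examples}
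\subsection{Sharpness}

\begin{Prop}\label{sharp}
For all $n\geq3$ and $r\geq2$, there are a terminal $n$-fold $X$ with one singular point $x$ and an embedding $f:\PP^1\to X$ through $x$, such that
\[ c(x)=(n-2)\Bigl(1-\frac1r\Bigr)\]
and equality holds in Theorem~\ref{main}.
\end{Prop}
\begin{proof}
Let $X$ be the quotient of $(\CC^2\setminus\{0\})\times\CC^{n-1}$ by $\CC^*$, acting with weights $(1,r,-1,\dots,-1)$. Its only singular point $x$ has type $\frac1r(1,-1,\dots,-1)$. The ages of the nontrivial group elements are $1+(n-2)j/r$ for $0<j<r$. So $X$ is terminal and $\mld_xX=1+(n-2)/r$, which gives the value of $c(x)$.

Let $C\cong\PP^1$ be the image of $(\CC^2\setminus\{0\})\times\{0\}$, and let $f$ be its inclusion. The invariant polynomials define a map to an affine variety whose only positive-dimensional fiber is $C$. Hence $C$ is the only complete curve in $X$, and $\dim_{[f]}\Mor(\PP^1,X)=3$. On the other hand $-K_X\cdot C=(r+2-n)/r$, so
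\[ -K_X\cdot C+n-c(x)=3.\qedhere\]
\end{proof}

\subsection{Positive characteristic}\label{wild}
The estimate of \cite{ct09} assumes that the quotient singularities are tame. The next example shows that no bound of the same kind holds without this assumption.

\begin{Prop}\label{charp}
Work over an algebraically closed field of characteristic $p>0$. Let $X$ be the quotient of $W=(\PP^4)^p$ by the group $G=\ZZ/p$ of cyclic permutations. For every $N$ there is a map $f:\PP^1\to X$, sending all points but one to the smooth locus, with
\[ \dim_{[f]}\Mor(\PP^1,X)\leq-K_X\cdot\PP^1-N.\]
\end{Prop}
\begin{proof}
The map $W\to X$ is \'etale outside the diagonal, which has codimension at least $4$. So $K_X$ is $\QQ$-Cartier and pulls back to $K_W$.

Let $C'$ be the smooth projective model of $y^p-y=x^e$, where $e$ is large and prime to $p$. Its genus is $g'=(p-1)(e-1)/2$. A generator $\sigma$ of $G$ acts on $C'$ by $y\mapsto y+1$, with one fixed point and with quotient $\PP^1$. Choose an embedding $u:C'\to\PP^4$ of degree $d>2g'-2$. Then
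\[ (u,u\sigma,\dots,u\sigma^{p-1}):C'\to W\]
is an equivariant embedding which meets the diagonal only at the fixed point. Let $f:\PP^1\to X$ be its quotient. We have $-K_X\cdot\PP^1=5d$.

Consider any deformation of $f$ over a smooth pointed curve $(T,0)$. The map $W\to X$ pulls back to an \'etale $G$-cover of an open subset of $T\times\PP^1$. Let $\mC$ be the normalization of $T\times\PP^1$ in this cover. The fiber $\mC_0$ is a generically reduced Cartier divisor on a normal surface, so it is reduced. Its normalization is $C'$. The embedding $C'\to W$ factors through $\mC_0$, so $\mC_0=C'$. Hence the nearby fibers are smooth of genus $g'$.

It follows that a general member of any component of $\Mor(\PP^1,X)$ through $[f]$ comes from the following data: a smooth curve of genus $g'$, a $G$-action on it, an isomorphism of the quotient with $\PP^1$, and a map of degree $d$ from the curve to $\PP^4$. These depend on at most $3g'-3$, $0$, $3$ and $5d+4(1-g')$ parameters respectively. Therefore
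\[ \dim_{[f]}\Mor(\PP^1,X)\leq5d+4-g',\]
and $g'$ can be taken arbitrarily large.
\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[AV02]{av02} D. Abramovich, A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002), 27--75.

\bibitem[Ar68]{ar68} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

\bibitem[BCHM10]{bchm} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[CT09]{ct09} J.-C. Chen, H.-H. Tseng, \emph{Cone theorem via Deligne-Mumford stacks}, Math. Ann. 345 (2009), 525--545.

\bibitem[CT26]{ct26} J.-C. Chen, H.-H. Tseng, \emph{On rational curves relative to a divisor}, preprint arXiv:2611.05809.

\bibitem[De01]{de} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer-Verlag, 2001.

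\bibitem[DL99]{dl99} J. Denef, F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999), 201--232.

\bibitem[EMY03]{emy03} L. Ein, M. Musta\c t\u a, T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003), 519--535.

\bibitem[FJLR26]{fjlr26} O. Fujino, E. Jovinelly, B. Lehmann, E. Riedl, \emph{A characterization of projective space via lengths of extremal rays}, preprint arXiv:2602.22192.

\bibitem[GHS03]{ghs03} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem[GX26]{gx26} B. Guo, S.-Y. Xie, \emph{Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, preprint arXiv:2609.28465.

\bibitem[HR19]{hr19} J. Hall, D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019), 1633--1675.

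\bibitem[JLR25]{jlr25} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint, 2025.

\bibitem[K et al92]{ketc} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211, 1992.

\bibitem[Ko92]{ko92} J. Koll\'ar, \emph{Cone theorems and bug-eyed covers}, J. Algebraic Geom. 1 (1992), 293--323.

\bibitem[Ko96]{ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer-Verlag, 1996.

\bibitem[Ko10]{ko10} J. Koll\'ar, \emph{Holomorphic and pseudo-holomorphic curves on rationally connected varieties}, Port. Math. 67 (2010), 155--179.

\bibitem[Ko13]{ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[KM98]{km98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Mo79]{mo79} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. (2) 110 (1979), 593--606.

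\bibitem[Vi89]{vi89} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989), 613--670.

\bibitem[Xu26]{xu26} Z. Xu, \emph{Free rational curves on singular Fano varieties}, preprint arXiv:2611.30137.
\end{thebibliography}
\end{document}
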